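\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\def\A{\mathbb A}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\id{{\rm id}}

\begin{document}
\title{Arnold diffusion from every open set.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We construct an arbitrarily small smooth time--periodic perturbation of two
free rotators for which every open set of initial conditions contains
unbounded motions. In fact, almost every point of an open dense set has an
unbounded orbit.

\section{The system and its motions.}

Let $\T=\R/\Z$ and $\A=\T\times\R$. We study Hamiltonians of the form
\begin{equation}\label{eq:main}
H=\frac{p_1^2+p_2^2}{2}+P(x_1,p_1,x_2,p_2,t),\qquad (x_i,p_i)\in\A,\quad t\in\T,
\end{equation}
and their period maps $f:\A\times\A\to\A\times\A$. ``Smooth'' means
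$C^\infty$. The norm $\|P\|_{C^r}$ is taken over the whole space and includes
the derivatives in $t$.

When $P$ is small, KAM tori occupy most of the volume of any given bounded
region. Arnold \cite{A} conjectured that a typical system of this kind is
nevertheless {\it topologically unstable}. In the form given in
\cite[Ch.~6]{AKN}, this means that {\it every} neighborhood of {\it every}
point contains an orbit whose actions change by a quantity of order one. We
have not found in the literature even one example with this property and with
a nondegenerate integrable part. Our main theorem provides such an example in
the lowest possible dimension; with only one action, invariant circles
confine all orbits.

\begin{thm}\label{thm:main}
For any $r$ and any $\eps>0$ there are a smooth $P$ with $\|P\|_{C^r}<\eps$
and disjoint open sets $\mathcal O_1,\mathcal O_2,\ldots\subset\A$ with dense
union, such that the tubes $\Omega_j=\mathcal O_j\times\A$ are $f$--invariant
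and the following holds for the system (\ref{eq:main}).
\begin{itemize}
\item[(a)] Every nonempty open set contains a point for which
$p_2(t)\to+\infty$, and a point for which $p_2(t)\to-\infty$, as
$t\to+\infty$.
\item[(b)] For Lebesgue almost every point of the open dense set
$\bigcup\Omega_j$, the action $p_2$ is unbounded both in the future and in
the past.
\item[(c)] Each tube $\Omega_j$ contains an orbit of $f$ which is dense in it.
\end{itemize}
\end{thm}

Thus the unbounded motions form a residual set, and they have positive
measure in every ball. There is no bounded invariant open set, so that no
invariant torus, periodic orbit or other compact invariant set is Lyapunov
stable. Adding free rotators gives (a) and (b) for any larger number of
actions.

On a bounded range of $p_2$ the kinetic energy can be replaced by a general
convex function. Consider a region
$\mathcal D=\{|p_2|\le\bar p,\ a_-(p_2)<p_1<a_+(p_2)\}$, where the bounds
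$a_\pm$ are continuous or infinite.

\begin{thm}\label{thm:convex}
Let $h$ be smooth on $\mathcal D$, let $\partial_1^2h>0$, and let
$\partial_1h(\cdot,p_2)$ take all real values for each $p_2$. For any $r$ and
any $\eps>0$ there is a smooth time--periodic $P$ with $\|P\|_{C^r}<\eps$
such that the period map of $h+P$ has the following properties. Every
nonempty open set contains a point with $p_2\to\bar p$ and a point with
$p_2\to-\bar p$ along the forward orbit. Almost every orbit in an open dense
set satisfies $\sup|p_2|=\bar p$.
\end{thm}

For instance, take $h=-\sqrt{1-p_1^2-p_2^2}$ and $\bar p<1$, and put $x_3=t$,
$p_3=-h-P$. This gives a perturbation of the part
$\{p_3>0,\ |p_2|\le\bar p\}$ of an energy surface of three free rotators.

We stress that these theorems give examples and assert nothing about typical
systems. They also do not answer Herman's question \cite{H} about an orbit
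dense in a whole energy surface, since each of our diffusing orbits stays in
its own tube.

\vskip 0.2 in

Diffusion for typical perturbations has been established by Cheng \cite{Ch},
by Kaloshin and Zhang \cite{KZ}, and by others; the analytic case is treated
in the recent preprint \cite{Gu}. In those results the neighborhoods to be
connected are chosen first, and the size of the perturbation depends on them.
For a fixed system, Kaloshin and Saprykina \cite{KS} constructed an orbit
whose closure has maximal Hausdorff dimension, and Guardia and Kaloshin
\cite{GK} obtained orbits accumulating on a set of KAM tori of large measure.
Such sets of tori are nowhere dense. Open sets of unbounded orbits were
constructed by Marco and Sauzin \cite{MS} (see also \cite{LMS}), with no
control of the rest of the phase space. For a linear integrable part, where
KAM theory does not apply, Fayad and Saprykina \cite{FS} obtained
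topologically weakly mixing perturbations.

Our construction uses several known ideas. Driving an action by a hyperbolic
system is a standard device, see \cite{Mo,MS,NP,GT2}. The hyperbolic island
of Section~\ref{sec:island} is that of Berger and Turaev \cite{BT}, which
goes back to Katok \cite{Ka} and Przytycki \cite{Pr}; Berger and Turaev also
showed that such islands occur arbitrarily near the identity. Periodic discs
are used as in \cite{GT1}. Approximation by products of shears is due to
Turaev \cite{Tu}. Commutators followed by a small correction were used by
Berger, Gourmelon and Helfter \cite{BGH} to realize non--conservative maps
exactly as return maps. Beyond these works we need control of the dynamics
{\it outside} the island, and this is the content of
Lemma~\ref{lem:staircase}.

\subsection{An informal picture of the construction}

\paragraph{Stage 1: steering.} Suppose that the first rotator has an {\it
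island}, that is, an open set where it moves like a linear Anosov map. Couple
it to the second rotator inside the island only. The phase of the push
received by the second rotator then depends on the position of the first one,
and hyperbolicity lets us prescribe these positions one after another.

\paragraph{Stage 2: islands everywhere.} To reach every open set, the islands
must be dense. We plant them one at a time, each in a place where the motion
is still integrable. So planting an island must leave the motion around it
exactly integrable on a dense set.

\paragraph{Stage 3: planting one island.} Picture a slow flow along a ring
road with alternating fast and slow stretches. On a fast stretch a tiny
perturbation can change the energy by an amount depending on the arrival
time. On a slow stretch it can change the arrival time by an amount depending
on the energy. In a thin middle lane these two shears compose to any map we
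like. In the other lanes they would normally create chaos. We prevent this by
making the travel times staircase functions of the energy with integer
plateaus, no two of which rise at the same energy. An integer delay is
invisible to the period map. Hence each outer lane feels at most one twist,
and stays integrable.

\section{The proof of Theorems \ref{thm:main} and \ref{thm:convex}.}

We use two facts proved later. Lemma~\ref{lem:staircase} of
Section~\ref{sec:staircase} plants one island, and Lemma~\ref{lem:steering}
of Section~\ref{sec:steering} describes the motion over an island. Sections
\ref{sec:island} and \ref{sec:shear} prepare the first of these.

\subsection{Islands and tame maps}

Throughout, $\beta$ is a fixed smooth nondecreasing function equal to $0$ on
$(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$. The time--one map of a
Hamiltonian $K=K_u$, $0\le u\le1$, is denoted by $\phi_K$. We recall two
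standard facts.

\begin{itemize}
\item[(F1)] Let $f$ be the period map of a time--periodic Hamiltonian $H$
with flow $f^t$. Then $f\circ\phi_K$ is the period map of
$H+\dot\beta(t)\,K_{\beta(t)}\circ(f^t)^{-1}$, $0\le t\le1$.
\item[(F2)] Let $\psi$ be a compactly supported area--preserving
diffeomorphism of a round disc, or a compactly supported Hamiltonian
diffeomorphism of $\T\times(-b,b)$. If $\psi$ is $C^{k+1}$--close to $\id$,
then $\psi=\phi_K$ with $K$ compactly supported in the same domain and
$\|K\|_{C^k}=O(\|\psi-\id\|_{C^{k+1}})$. (Multiply the generating function of
$\psi$ by $u$.)
\end{itemize}

Let $A$ be a power of
$\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$, specified in
Section~\ref{sec:steering}. It has eigenvalues $\lambda>1$ and
$\lambda^{-1}$, its eigendirections are orthogonal, and it fixes each point
of $Z=\{0,\frac12\}^2\subset\T^2$.

Let $F$ be an area--preserving diffeomorphism of a surface. An open set $U$
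is {\it periodic} if, for some $q$, the sets $U,\ldots,F^{q-1}U$ are disjoint
and $F^qU=U$. Their union is the {\it cycle} of $U$, and $F^q|_U$ is the {\it
return map}. A periodic open set is called
\begin{itemize}
\item an {\it integrable annulus} if it has symplectic coordinates
$(\theta,J)\in\T\times(J_1,J_2)$ in which the return map is
$(\theta+\omega(J),J)$;
\item an {\it island} if it is the image of a local diffeomorphism $\pi$,
defined on $\T^2\setminus Z$, which has constant Jacobian, identifies exactly
the pairs $\pm z$, and satisfies $F^q\circ\pi=\pi\circ A$.
\end{itemize}
We call $F$ {\it tame} if it comes with a finite, possibly empty, list of
islands with disjoint cycles, such that these cycles and the integrable
annuli together cover a dense set. We need three remarks.

\begin{itemize}
\item[(T1)] An island never meets an integrable annulus. Indeed, hyperbolic
periodic points are dense in the former and absent from the latter.

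\item[(T2)] An invariant open set which meets an integrable annulus contains
one. If the intersection has a point with irrational $\omega$, then it
contains the circle through this point, and so the nearby circles. Otherwise
$\omega$ is locally constant and rational there. Then a small disc is
periodic with return map $\id$, and we remove its center.

Consequently, suppose that we change a tame map inside an invariant open set
disjoint from its islands, and that the new map is tame on this set. Then the
new map is tame.

\item[(T3)] Let $k$ be a function with a complete flow, all of whose regular
levels are unions of circles. Let $R$ be the identity, or a rotation of
finite order of the cylinder which preserves $k$. Then $R\circ\phi_k$ is
tame. Indeed, by Sard's theorem, an open disc on which $k$ is not constant
meets a regular circle, and action--angle variables near this circle give an
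integrable annulus. Where $k$ is constant, small discs are periodic with
return map $\id$.
\end{itemize}

\subsection{Making the islands dense}\label{sec:dense}

{\bf Claim.} {\it Let $F$ be tame, and let $U$ be a nonempty open set
disjoint from the cycles of its islands. Three successive perturbations
$F\mapsto F\circ\phi_K$ produce a tame map with an additional island lying in
$U$. Each $K$ has compact support disjoint from the old islands, and can be
taken as small as we please in any $C^k$ norm.}

\begin{enumerate}
\item {\it A resonance.} The set $U$ contains a point $(\theta_0,J_0)$ of an
integrable annulus. Taking for $K$ a small function of $J$ on this annulus,
we arrange that $\omega(J_0)=a/b$ is rational and $\omega'(J_0)\ne0$. The
return map is now $R\circ\phi_k$, where $R$ is the rotation by $a/b$ and
$k'(J)=\omega(J)-a/b$.

\item {\it A periodic disc.} Near $J_0$ we have $k={\rm const}\pm y^2/2$ for
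a local coordinate $y(J)$. The functions $\xi=(\theta-\theta_0)/y'(J)$ and
$y$ are symplectic coordinates near $(\theta_0,J_0)$. Let $\chi$ be a bump
function with small support, equal to $1$ near this point. Form $\tilde k$ by
adding to $k$ the function $\pm\frac12(2\pi/N)^2\xi^2\chi$ and its
$R$--translates, where $N$ is a large integer. The small Hamiltonian
$K_u=(\tilde k-k)\circ\phi_{uk}$ changes the return map into
$R\circ\phi_{\tilde k}$. The new map is tame by (T1)--(T3). Near
$(\theta_0,J_0)$ the map $\phi_{\tilde k}$ is a linear elliptic rotation of
order $N$. Hence a small round disc $D\subset U$, near this point but not
containing it, is periodic with return map $\id$.

\item {\it An island.} By Lemma~\ref{lem:staircase} and (F2) there is an
arbitrarily small $K$, supported in $D$, such that $\phi_K$ is tame and has
an island. The return map of $F\circ\phi_K$ to $D$ is $\phi_K$. Together with
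(T2), this proves the Claim.
\end{enumerate}

Now start with $F(x_1,p_1)=(x_1+p_1,p_1)$ and go through a countable basis of
open subsets of $\A$. Apply the Claim to each set that misses the cycles
constructed so far, and realize the perturbations by (F1). We require the
$i$-th term added to the Hamiltonian to have $C^{r+i}$ norm less than
$\eps2^{-i-1}$. The limit is a smooth Hamiltonian
$\frac12p_1^2+P_1(x_1,p_1,t)$ with $\|P_1\|_{C^r}<\eps/2$. An island is never
disturbed after its creation. So the limiting period map $F$ has islands
$O_j=\pi_j(\T^2\setminus Z)$, with periods $q_j$, whose cycles $\mathcal O_j$
are disjoint and have dense union.

\subsection{Coupling the rotators}\label{sec:coupling}

In Section~\ref{sec:steering} we define a function $V(z,x)$ on
$\T^2\times\T$ which is even in $z$ and vanishes for $z$ near $Z$. Let
$\rho(p)=e^{-p^2}$ and set
$$
W_j(\pi_j(z),x_2,p_2)=\delta_j\,\rho(p_2)\,V(z,x_2)
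$$
on $O_j\times\A$, with $W_j=0$ elsewhere. Apply (F1), with $K=W=\sum W_j$, to
the uncoupled Hamiltonian $\frac12|p|^2+P_1$. Differentiating the $j$-th
added term in $t$ produces powers of $p_2$, and these are absorbed by $\rho$.
Thus this term has $C^{r+j}$ norm less than $\eps2^{-j-1}$ if $\delta_j>0$ is
small. This defines $P$.

The tubes $\Omega_j$ are invariant under the resulting period map. The return
map to $O_j\times\A$ lifts, through $\pi_j$, to the map $g$ of
Lemma~\ref{lem:steering}, with $I=\R$ and $\omega(p)=q_jp$. We take
$\delta_j$ small enough for that lemma. Every nonempty open set meets some
tube, so statements (a), (b) and (c) of the lemma give those of
Theorem~\ref{thm:main}.\qed

\subsection{A general integrable part}

To prove Theorem~\ref{thm:convex} we first create a dense family of regions
with a product structure. We keep track of two kinds of sets.

A {\it sheet} is an invariant set with symplectic coordinates
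$(\theta,J,\varphi,p_2)$, where $(\theta,\varphi)\in\T^2$, $|p_2|\le\bar p$,
and $J$ runs over an open interval depending on $p_2$. We require that
$f=\phi_k$ there, where $k=k(J,p_2)$, $k_{JJ}>0$, and the range of
$k_J(\cdot,p_2)$ does not depend on $p_2$. Initially the whole space is a
sheet.

A {\it well} is a periodic set symplectomorphic to
$D\times\T\times[-\bar p,\bar p]$, with $D\subset\R^2$ open and with last
coordinate $p_2$. We require its return map to be the product of a tame map
of $D$ and a map $(\varphi+\omega(p_2),p_2)$.

Let an open set $U$ meet a sheet. Choose a point of the intersection at which
$k_J=a/b$ is rational, and let $\theta_0$ be its first coordinate. The curve
$k_J=a/b$ is a graph over all of $[-\bar p,\bar p]$. Near it
$$
k-aJ/b=k_0(p_2)+y^2/2,\qquad y=y(J,p_2),\quad y_J>0 .
$$
For $\theta$ near $\theta_0$, the functions $\xi=(\theta-\theta_0)/y_J$, $y$,
$\varphi-\xi\,y_{p_2}$, $p_2$ are symplectic coordinates. Take bump functions
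$\chi_1,\chi_2\ge0$ with small supports, equal to $1$ near $0$. Form
$\tilde k$ by adding to $k-aJ/b$ the function $-\nu\chi_1(\xi)\chi_2(y)$ and
its translates under the rotation $R$ of $\theta$ by $a/b$. As in
Section~\ref{sec:dense}, for small $\nu>0$ a small perturbation replaces $f$
by $R\circ\phi_{\tilde k}$, and still $\tilde k_{JJ}>0$. By (T3), the set
$\{\tilde k<k_0\}$ is the cycle of a well containing the chosen point. The
set $\{\tilde k=k_0\}$ is nowhere dense.

The remainder consists of two sheets. Indeed, it is filled by the graphs
$J=J_\pm(\theta,E,p_2)$ on which $\tilde k-k_0=E>0$. Pass to action--angle
variables, with actions $\bar J=\int_0^1J_\pm\,d\theta$ and $p_2$. Since
$J_\pm$ has period $1/b$ in $\theta$, the map $R$ is still the rotation by
$a/b$. The new frequency is $a/b+1/\bar J_E$. From
$$
\partial_EJ_\pm=1/\tilde k_J,\qquad
\partial_E^2J_\pm=-\tilde k_{JJ}/\tilde k_J^3
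$$
we see that its derivative in $\bar J$, which is $-\bar J_{EE}/\bar J_E^3$,
is positive. Moreover $|\bar J_E|\to\infty$ as $E\to0$, because the
perturbation vanishes on an arc of values of $\theta$. So the old range of
frequencies is simply cut at $a/b$, for every $p_2$.

Now go through a countable basis of open sets. At each stage finitely many
sheets and cycles of wells cover a dense set. If the next open set meets no
such cycle, we create a well meeting it. Then, applying the Claim to the
factor $D$ if necessary, we make it meet the cycle of a set
$O\times\T\times[-\bar p,\bar p]$, where $O$ is an island. All these
perturbations have compact support. We take them so small that the
Hamiltonians, their flows and the inverse flows converge. Finally we couple
as in Section~\ref{sec:coupling}, with $\rho$ positive exactly on
$I=(-\bar p,\bar p)$. Statements (a) and (b) of Lemma~\ref{lem:steering} give
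Theorem~\ref{thm:convex}.\qed

\section{The island Lemma.}\label{sec:island}

We begin with a model which is far from the identity. The construction is
that of \cite{BT}; we include it to make its tameness visible.

\begin{lem}\label{lem:island}
On any open round disc $\Delta$ there is a compactly supported Hamiltonian
whose time--one map $G$ is tame and has an invariant island.
\end{lem}

\noindent{\bf Proof.} Near a point of $Z$ take orthonormal eigencoordinates
$u=\sqrt{2\varrho}\cos\vartheta$, $v=\sqrt{2\varrho}\sin\vartheta$. The area
form is $d\varrho\wedge d\vartheta$, and $A$ is the time--one map of
$(\log\lambda)\,\varrho\sin2\vartheta$. Replace the point by the disc
$-1\le\varrho\le0$, with center $\varrho=-1$ and with the same area form.
Extend $A$ to this disc as the time--one map of
$(\log\lambda)\chi(\varrho)\varrho\sin2\vartheta$, where $\chi=1$ for
$\varrho\ge-\frac14$ and $\chi=0$ for $\varrho\le-\frac12$. The circle
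$\varrho=0$ is invariant, and the extension is smooth across it.

Do this at all four points. The involution $z\mapsto-z$ extends by
$\vartheta\mapsto\vartheta+\pi$ and commutes with the new map. It fixes only
the four centers, near which our map is the identity. The quotient is a
sphere, with symplectic polar coordinates $((\varrho+1)/2,2\vartheta)$ at the
centers. On it we obtain a smooth area--preserving map. This map has an
island whose complement consists of four discs carrying autonomous flows, so
it is tame by (T3).

Remove a small closed disc around one center. Up to a constant factor in the
area, the rest is symplectomorphic to $\Delta$. Finally, every compactly
supported area--preserving diffeomorphism of a disc is the time--one map of a
compactly supported Hamiltonian, by the theorems of Smale \cite{Sm} and Moser
\cite{Mos}.\qed

\section{The shear Lemma.}\label{sec:shear}

From now on $\Delta\subset(0,1)\times(-1,1)$ lies in the cylinder with
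coordinates $(\theta,J)$. A {\it bent shear} is a map $L=S^{-1}BS$, where
$$
S(\theta,J)=(\theta,J+M(\theta)),\qquad B(\theta,J)=(\theta+\sigma(J),J),
$$
$M$ has zero mean, and $\sigma$ is supported in $(-2,2)$. We write $G$ as a
product of bent shears and of errors which are smaller than any prescribed
power of the number of factors.

\begin{lem}\label{lem:shear}
Fix $N$. For all large integers $m$ we have, with $n=m^3$,
\begin{equation}\label{eq:word}
G=L_nC_n\cdots L_2C_2\,L_1C_1 .
\end{equation}
Here the $L_i$ are bent shears given by functions $M_i,\sigma_i$, with
$M_n=0$, and $C_i=\phi_{K_i}$ with $K_i$ supported in $\T\times(-2,2)$. For
each $k$, uniformly in $i$,
$$
\|M_i\|_{C^k}+\|\sigma_i\|_{C^k}=O(1),\qquad \|K_i\|_{C^k}=O(m^{-N}).
$$
\end{lem}

\noindent{\bf Proof.} Say that a map depending on $m$ has {\it order} $a$ if
it equals $\phi_K$, where $K$ is supported in $|J|\le b$ for some fixed $b<2$
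and $\|K\|_{C^k}=O(m^{-a})$ for every $k$. We claim: {\it a map of order
$a\ge1$ equals $\Pi\circ C$, where $C$ has order $3a/2$ and $\Pi$ is a
product of at most $4m+1$ bent shears with bounded $M$ and $\sigma$.}

\paragraph{One harmonic.} Expand $\bar K=\int_0^1K_u\,du$ in a real Fourier
series in $\theta$. Consider a nonzero term $g(J)\cos2\pi j\theta$ with
$j\ge1$; sines are treated in the same way. We have
$\|g\|_{C^k}=O(m^{-a}j^{-l})$ for all $k$ and $l$. Put
$$
M=\|g\|_{C^0}^{1/2}\cos2\pi j\theta,\qquad \sigma=\|g\|_{C^0}^{-1/2}g .
$$
The interpolation inequality
$\|g\|_{C^k}\le{\rm const}\,\|g\|_{C^0}^{1/2}\|g\|_{C^{2k}}^{1/2}$ shows that
both $M$ and $\sigma$ are $O(m^{-a/2}j^{-1})$ in every $C^k$.

If $s'=\sigma$, then $B$ and $L$ are the time--one maps of $s(J)$ and of
$s(J+M(\theta))$. Therefore $B^{-1}L$, which is a product of two bent shears,
is generated by
$$
s\bigl(J+M(\theta+u\sigma(J))\bigr)-s(J)
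=g(J)\cos2\pi j\theta+O(m^{-3a/2}j^{-3}),
$$
with the estimate holding in every $C^k$. This Hamiltonian is supported in
$|J|\le b+o(1)$.

\paragraph{All harmonics.} The term with $j=0$ generates a shear by itself.
Let $\Pi$ be the product of this shear and of the maps $B^{-1}L$ for all
terms with $1\le j\le m$. The terms with $j>m$ add up to $O(m^{-2a})$. By
concatenation, $C=\Pi^{-1}\phi_K$ is generated, over some time interval, by a
Hamiltonian $\hat K_u$ such that for every $k$
$$
\int\|\hat K_u\|_{C^k}\,du=O(m^{-a}),\qquad
\Bigl\|\int\hat K_u\,du\Bigr\|_{C^k}=O(m^{-3a/2}).
$$
By the first estimate and Gronwall's inequality, $C-\id$ differs from the
Hamiltonian vector field of $\int\hat K_u\,du$ by $O(m^{-2a})$ in every
$C^k$. By the second estimate and (F2), $C$ has order $3a/2$. This proves the
claim.

\paragraph{Conclusion.} Cut the isotopy from $\id$ to $G$ into $m$ equal
parts. Each part has order $1$, with uniform constants. Apply the claim $l$
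times to each part, where $(3/2)^l\ge N$. This uses at most $ml(4m+1)<m^3$
bent shears. Inserting identity maps, we obtain (\ref{eq:word}).\qed

\vskip 0.1 in

Each map in (\ref{eq:word}) has a lift to the plane which is the identity for
large $|J|$. The equality (\ref{eq:word}) holds for these lifts as well.

\section{The staircase Lemma.}\label{sec:staircase}

\begin{lem}\label{lem:staircase}
For any disc and any $r$ there are compactly supported area--preserving
diffeomorphisms of the disc, arbitrarily $C^r$--close to the identity, which
are tame and have an island.
\end{lem}

\noindent{\bf Proof.} The annulus $\T\times(-4,4)$ embeds in the disc with
constant Jacobian, so it suffices to work in this annulus. Its coordinates
are $(x,y)$. We will choose integers $d\ge4$, $s$, $N$, $m$, in this order.
We use the word (\ref{eq:word}) and set
$$
n=m^3,\qquad \kappa=m^{-d},\qquad \mu=m^{-2s},\qquad
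\alpha=\kappa\mu\,m^{-9}.
$$
Constants $C$ may depend on everything except $m$. Exponents $c$ depend {\it
only on $r$}; this is what makes the order of the choices possible.

\paragraph{1. Fast and slow zones.} Fix a smooth $a_0:\T\to[0,1]$ equal to
$1$ on $[-\frac18,\frac18]$ and to $0$ on $[\frac14,\frac34]$, and let
$a(x)=\mu+(1-\mu)a_0(nx)$. The points $x_i=(i-1)/n$ divide the circle into
$n$ {\it cells} $[x_i,x_{i+1}]$. Around $x_i$ lies the $i$-th {\it fast zone}
$|x-x_i|\le1/(8n)$, where $a=1$. The middle half of each cell is a {\it slow
zone}, where $a=\mu$.

Consider the Hamiltonian $\kappa\,(a(x)y+y^{2s+1})$. We label its level
curves $y=Y(x,w)$ by their height $w\in[-2,2]$ in the slow zones:
$$
a(x)Y+Y^{2s+1}=e(w),\qquad e(w)=\mu w+w^{2s+1}.
$$
Note that $|Y|\le|w|$. The time $\tau(w)$ needed to cross a cell is given by
\begin{equation}\label{eq:time}
\kappa\,e'(w)\,\tau(w)=\int_0^{1/n}\partial_wY\,dx .
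\end{equation}
We claim that for all $k\ge0$
\begin{equation}\label{eq:symbol}
|e^{(k+1)}|\le Cm^ke',\qquad \kappa\,e'\,|\tau^{(k)}|\le Cm^k .
\end{equation}
Put $\varrho=|w|+1/m$. Then $e'\ge\varrho^{2s}/C$ and
$|e^{(j)}|\le C\varrho^{2s+1-j}$, which gives the first inequality. As a
function of $(a,e)$ with $a\ge0$, the root $Y$ is smooth away from the
origin, and $Y(v^{2s}a,v^{2s+1}e)=vY(a,e)$ for $v>0$. Since
$a^{1/(2s)}+|e|^{1/(2s+1)}\ge\varrho$, it follows that
$|\partial_e^lY|\le C\varrho^{1-l(2s+1)}$ for $l\ge1$. The chain rule now
gives $|\partial_w^{k+1}Y|\le C\varrho^{-k}\le Cm^k$. The second inequality
follows by differentiating (\ref{eq:time}) and using induction on $k$.

\paragraph{2. Staircases.} Divide the $w$--axis into {\it steps} of length
$m^{-5}$, with $0$ as an endpoint, and divide each step into $2n+1$ equal
pieces. In every step, call the piece with number $2i$ an {\it $i$-riser}.
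The risers are at distance at least $m^{-8}/3$ from each other and from $0$.
In terms of the energy $E=\kappa e(w)$, since $e'\ge\mu$,
\begin{equation}\label{eq:gap}
\mbox{the risers are at least $m\alpha/3$ away from each other and from $0$.}
\end{equation}

Let $\bar\tau_i$ be the function which equals the integer part
$\lfloor\tau\rfloor$ at the endpoints of the steps, is locally constant off
the $i$-risers, and is an affinely rescaled copy of $\beta|_{[0,1]}$ on each
$i$-riser. We want the crossing time of the $i$-th cell to be
$$
\tau_i(w)=\bar\tau_i(w)-\sigma_i(\kappa e(w)/\alpha).
$$
The last term is supported in $|w|\le2m^{-9}$, where $e'\le C\mu$. Define
$$
\Sigma_i(w)=\int_0^w(\tau_i-\tau)\,\kappa e'\,dw .
$$
By (\ref{eq:symbol}), $e'$ changes by a bounded factor on a step, and
$$
|\Sigma_i'|\le C(m\cdot m^{-5}+\kappa)\le Cm^{-4}.
$$
Also $\kappa e'|\tau_i^{(k)}|\le Cm^{9k}$, and so
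$\|\Sigma_i\|_{C^{r+2}}\le Cm^c$.

Let $b_i(x)$ be a rescaled copy of a fixed bump function, supported inside
the $i$-th slow zone and having integral $1$; thus $|b_i|\le Cm^3$. Replace
the level curves by
$$
y=Y(x,w)+\sum_ib_i(x)\Sigma_i(w).
$$
In the slow zones $Y=w$, so that $\partial_wy=1+O(1/m)$ there. Hence the new
curves foliate an annulus contained in $|y|<3$. Let $E(x,y)$ be the function
equal to $\kappa e(w)$ on the curve with label $w$. Outside the slow zones it
is the old Hamiltonian. By (\ref{eq:time}), applied to the new curves, its
flow crosses the $i$-th cell in time $\tau+\Sigma_i'/(\kappa e')=\tau_i$.
From now on we regard $\tau_i$ as a function of $E$.

Fix $\chi$ supported in $(-3,3)$ and equal to $1$ on $[-2,2]$. Let $\Phi$ be
the time--one map of $E\chi(E/\kappa)$, extended by zero. By the implicit
function theorem this Hamiltonian has $C^{r+1}$ norm at most $C\kappa m^c$.
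{\it We choose $d>c$.} Then $\Phi\to\id$ in $C^r$ as $m\to\infty$.

\paragraph{3. Kicks.} We work in the invariant annulus
$\mathcal A=\{|E|<2\kappa\}$. To the $i$-th fast zone we attach symplectic
coordinates $(\theta,E)$, where $\theta$ is the time since crossing $x=x_i$.
In these coordinates $\Phi(\theta,E)=(\theta+1,E)$. Inside the zone
\begin{equation}\label{eq:chart}
\theta=\frac{x-x_i}{\kappa\,(1+(2s+1)y^{2s})},\qquad E=\kappa\,(y+y^{2s+1}).
\end{equation}
In particular the zone contains the set $|\theta|\le m/C$.

On the $(\theta,E)$--plane, let $\hat S_i$ and $\hat C_i$ be the time--one
maps of
$$
-\alpha\,\chi(2E/\kappa)\int_0^\theta M_i
\qquad\mbox{and}\qquad \alpha K_i(\theta,E/\alpha).
$$
They commute with $\Phi$ and change $E$ by at most $C\alpha$. For
$|E|\le\kappa/2$ they are exactly $S_i$ and $C_i$, written in the variable
$J=E/\alpha$. We have $\hat S_n=\id$, and we put $\hat S_0=\id$. The map
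$$
\Psi_i=\hat S_i\,\hat C_i\,\hat S_{i-1}^{-1}
$$
is generated by a Hamiltonian $Q_i$ which has period $1$ in $\theta$, is
supported in $|E|\le3\kappa/2$, and satisfies
$$
\|Q_i\|_{C^{r+2}}\le C\alpha\kappa^{-r-2}+C\alpha^{-r-1}m^{-N}\le Cm^{-s}.
$$
The last inequality holds if $s\ge d(r+2)$ and $N$ is large in terms of $r$,
$d$ and $s$.

Let $\Gamma_i$ be the time--one map of $\beta(\theta)Q_i$. It is the identity
for $\theta\le0$ and equals $\Psi_i$ for $\theta\ge1$. Since $\Psi_i$
commutes with $\Phi$, the map $\Gamma_i\Phi\Gamma_i^{-1}$ differs from $\Phi$
only for $|\theta|\le3$, $|E|\le3\kappa/2$. Define
$$
F=\Gamma_i\Phi\Gamma_i^{-1}\ \mbox{ in the $i$-th fast zone of $\mathcal A$},
\qquad F=\Phi\ \mbox{ elsewhere}.
$$
By (\ref{eq:chart}), the $C^r$ distance from $\Phi^{-1}F$ to $\id$, measured
in the coordinates $(x,y)$, is at most $Cm^{-s}\kappa^{-c}$. {\it We choose
$s>d\max(c,r+2)$, and then $N$.} Now $F\to\id$ in $C^r$ as $m\to\infty$. It
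remains to describe the dynamics of $F$.

\paragraph{4. One lap.} Lift $F$ to the universal cover of $\mathcal A$.
Identify the cover with the strip $\R\times(-2\kappa,2\kappa)$, using the
coordinates attached to the first fast zone. Every orbit crosses all the
cells from left to right. So there is a unique symplectic diffeomorphism
$\Xi$ of the strip which is the identity on $-5\le\theta\le-4$ and satisfies
$F\,\Xi=\Xi\,\Phi$.

An orbit which has the form $\Phi^k\zeta$ before the $i$-th kick has the form
$\Gamma_i\Phi^k\zeta$ during the kick, and the form $\Phi^k\Psi_i\zeta$ after
it. Passing to the coordinates of the next fast zone amounts to applying
$$
\hat B_i(\theta,E)=(\theta-\tau_i(E),E).
$$
Following the orbit through all $n$ cells, we find that $\Xi$ conjugates the
deck transformation $x\mapsto x-1$ to
\begin{equation}\label{eq:lap}
\mathcal R=\hat B_n\Psi_n\cdots\hat B_1\Psi_1
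=\hat L_n\hat C_n\cdots\hat L_1\hat C_1,\qquad
\hat L_i=\hat S_i^{-1}\hat B_i\hat S_i .
\end{equation}
Thus {\it $F|_{\mathcal A}$ is symplectically conjugate to the unit
translation $\Phi$, acting on the quotient of the strip by $\mathcal R$.}

Where $\tau_i$ is locally a constant integer, $\hat B_i$ is a power of $\Phi$
and commutes with $\hat S_i$. Therefore $\hat L_i$ is locally a power of
$\Phi$ at all points whose energy is farther than $C\alpha$ from $0$ and from
the $i$-risers. Moreover $\hat C_i=\id$ for $|E|\ge2\alpha$.

\paragraph{5. The middle lane.} On the strip $|E|<m\alpha/4$ it follows from
(\ref{eq:gap}) that $\hat L_i=\Phi^{-\lfloor\tau(0)\rfloor}L_i$, in the
variable $J=E/\alpha$. So (\ref{eq:word}) and (\ref{eq:lap}) give
$$
\mathcal R=\Phi^{-q}G,\qquad q=n\lfloor\tau(0)\rfloor ,
$$
where $G$ acts on all integer translates of $\Delta$. In the quotient, the
disc $\Delta$ has period $q$ and return map $G$. By Lemma~\ref{lem:island},
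$F$ has an island and is tame on the cycle of $\Delta$. Outside the
translates of $\bar\Delta$ we have $\mathcal R=\Phi^{-q}$, so small discs
there are periodic with return map $\id$.

\paragraph{6. The other lanes.} Take a point of the strip with
$|E|\ge m\alpha/4$, and let the nearest riser be an $i$-riser. The point has
a neighborhood $\hat S_i^{-1}(\R\times\mathcal I)$, with $\mathcal I$ a short
interval, on which $E$ varies by at most $C\alpha$. This neighborhood is
invariant under $\Phi$ and $\hat L_i$. By (\ref{eq:gap}), all the other
factors in (\ref{eq:lap}) act on it as powers of $\Phi$. After conjugation by
$\hat S_i$, the map $\Phi$ is unchanged and $\mathcal R$ becomes
$(\theta-\mathcal T(E),E)$ with $\mathcal T>0$. The quotient is an integrable
annulus, with angle $\theta/\mathcal T(E)$ and action $\int\mathcal T\,dE$.

Finally, outside $\mathcal A$ we have $F=\Phi$, and (T3) applies. Hence $F$
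is tame, and Lemma~\ref{lem:staircase} is proved.\qed

\section{The steering Lemma.}\label{sec:steering}

We now specify $V$ and $A$. Choose five round discs
$D_0,D_1,D_2,D_3,D_*\subset\T^2$, of a common radius $2\ell$, such that the
closures of these discs and of their images under $z\mapsto-z$ are pairwise
disjoint and miss $Z$. For $0\le j\le3$ let $\chi_j$ be an even smooth
function, equal to $1$ on $D_j$ and to $0$ on the other four discs and near
$Z$. Put
$$
V(z,x)=-\frac1{2\pi}\sum_{j=0}^3\chi_j(z)\sin2\pi(x-j/4).
$$
The eigendirections of
$\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ are irrational.
Hence there is a length $\ell_1$ with the following property: every stable or
unstable segment of length $\ell_1$ contains, for each of the five discs, a
subsegment of length $\ell$ whose midpoint is within $\ell/5$ of the center
of that disc. We take for $A$ a power so high that
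$\lambda\ge\max(8,2\ell_1/\ell)$.

Let $I\subset\R$ be an open interval. Let $\rho\ge0$ be a bounded smooth
function on $\R$ with bounded derivatives, positive exactly on $I$. Let
$T(x,p)=(x+\omega(p),p)$, with $\omega'$ and $\omega''$ bounded. We give
$\T^2$ any constant area form and consider, on $X=\T^2\times\T\times I$, the
map
$$
g=(A\times T)\circ\phi,\qquad \phi=\phi_{\delta\rho(p)V(z,x)} .
$$
It commutes with $z\mapsto-z$ and preserves $Z\times\T\times I$.

\begin{lem}\label{lem:steering}
For all sufficiently small $\delta>0$:
\begin{itemize}
\item[(a)] every nonempty open subset of $X$ contains a point with
$p\to\sup I$, and a point with $p\to\inf I$, along the forward orbit;
\item[(b)] for almost every point, neither the forward nor the backward orbit
stays in a compact subset of $X$;
\item[(c)] if $\omega'$ has no zeros, then $g$ has a dense orbit in $X$.
\end{itemize}
\end{lem}

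\noindent{\bf Proof.} Let $u$ and $v$ be the unstable and stable coordinates
on $\T^2$. We use the norm $|v|+|x|+(1+\sup|\omega'|)|p|$ on vectors
$(v,x,p)$; the derivative of $A\times T$ on such vectors has norm at most
$2$. Fix $\eta>0$ with
$$
\eta\ell_1\le\min(\ell/4,\,1/24),\qquad \eta\sup|\omega''|\le1 .
$$
Call a curve {\it admissible} if it is a graph $(v,x,p)=\gamma(u)$ with
$\|\gamma'\|\le\eta$ and $\|\gamma''\|\le\eta$. Its {\it length} is the
length of the $u$--interval.

The map $A\times T$ takes such a graph to a graph whose derivatives are
bounded by $2\eta/\lambda$ and $3\eta/\lambda^2$. Since $\phi$ is
$O(\delta)$--close to $\id$ in $C^2$, for small $\delta$ the map $g$ takes
admissible curves to admissible curves. The induced map $u\mapsto\bar u$
satisfies
\begin{equation}\label{eq:expand}
\lambda/2\le\bar u'\le2\lambda,\qquad|\bar u''|\le1 .
\end{equation}
In particular, some image of any nonempty open set contains an admissible
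curve of length $\ell_1$.

Take such a curve, and choose one of the five discs. The curve contains a
subcurve of length $\ell$ on which $z$ is within
$\ell/2+\ell/5+\ell/4<\ell$ of the center of the disc. The image of this
subcurve again has length at least $\ell_1$. Repeating the choice, we get
nested compact subcurves. Thus we can prescribe, one after another, the discs
to be visited.

\paragraph{Proof of (a).} Over $D_j$ the flow defining $\phi$ does not move
$z$, and
$$
\dot p=\delta\rho(p)\cos2\pi(x-j/4),\qquad \dot x=O(\delta).
$$
On an admissible curve of length $\ell_1$ the angle $x$ varies by at most
$1/24$. So there is $j$ such that $|x-j/4|\le1/6$ (mod $1$) on the whole
curve. If we choose $D_j$, then $|x-j/4|\le1/5$ during the flow, and
$\dot p\ge\delta\rho(p)/4$. After $k$ such choices, $p$ is at least the value
at time $k$ of the solution of $\dot p=\delta\rho(p)/4$ with the same initial
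value. This solution tends to $\sup I$. Choosing the index $j+2$ (mod $4$)
each time gives $p\to\inf I$ instead.

\paragraph{Proof of (b).} Fix a compact interval $I'\subset I$, and let $Y$
be the closed set of points whose forward orbits keep $p\in I'$. A fixed
number $k_0$ of the above choices takes any $p\in I'$ out of $I'$. By
(\ref{eq:expand}), every admissible curve of length $\ell_1$ therefore
contains a subcurve of length $\ell_1(2\lambda)^{-k_0}$ disjoint from $Y$.

Now take a point on a straight line parallel to the $u$--axis. For each $k$
it lies in an interval of this line which $g^k$ maps onto an admissible curve
of length $\ell_1$. By (\ref{eq:expand}), the $i$-th image of this interval
has length at most $\ell_1(2/\lambda)^{k-i}$. So the intervals shrink to the
point, and the distortion of $g^k$ on them is bounded independently of $k$.
Since $g(Y)\subset Y$, a fixed proportion of each interval misses $Y$. Hence
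$Y$ has no density points on any such line, and by Fubini's theorem $Y$ has
measure zero. It remains to exhaust $I$ by countably many intervals $I'$.

For backward orbits we use the map
$\check g=\phi\,g^{-1}\phi^{-1}=(A\times T)^{-1}\circ\phi^{-1}$. It has the
same form as $g$, with $u$ and $v$ exchanged and with the signs of $\omega$
and $\delta$ reversed. So all of the above applies to it.

\paragraph{Proof of (c).} By Baire's theorem it suffices to connect any two
nonempty open sets $U,U'\subset X$ by an orbit. Let $N\subset\T\times I$ be
open and nonempty. An {\it unstable slab over $N$} is the product of a
straight unstable segment of length $\ell_1$ with $N$. Stable slabs are
defined similarly.

Choosing $D_*$ every time, we find a point $(z,x,p)$ in some image of $U$
whose forward iterates all lie within $\ell$ of the center of $D_*$. Since
this image is open, it contains a set $\sigma\times N$, where $\sigma$ is an
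unstable segment of length $\ell\lambda^{-i}$ centered at $z$. This set and
its first $i$ images lie over $D_*$, where $g=A\times T$. So the next image
contains an unstable slab, over some set $N_1$. In the same way, some image
$\check g^k\phi(U')=\phi\,g^{-k}(U')$ contains a stable slab, over some set
$N_2$.

Let $\Theta$ be the map of $\T\times I$ by which $\phi$ acts over $D_0$. The
image of an unstable slab over $N$ contains unstable slabs over $T(N)$ and
over $T\Theta(N)$. Let $\mathcal N$ be the union of the images of $N_1$ under
all compositions of $T$ and $T\Theta$. We show that $\mathcal N$ is dense.

Let $\mathcal P$ be the closure in $I$ of the set of values of $p$ on the
open set $\mathcal N$. The values of $p$ with irrational $\omega(p)$ are
dense, and $T(\mathcal N)\subset\mathcal N$. Hence
$\overline{\mathcal N}=\T\times\mathcal P$. The map $\Theta$ increases $p$ on
the line $x=0$ and decreases it on the line $x=1/2$. Since
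$T\Theta(\overline{\mathcal N})\subset\overline{\mathcal N}$, the set
$\mathcal P$ contains a neighborhood of each of its points. Thus
$\mathcal P=I$.

It follows that some image $g^l(U)$ contains an unstable slab over a set
which meets $N_2$. By the choice of $\ell_1$, the segments of this slab and
of the stable slab cross inside $D_*$. So the two slabs have a common point
over $D_*$, and $\phi$ fixes this point. It lies in
$g^l(U)\cap g^{-k}(U')$, which proves (c).\qed

\begin{thebibliography}{AKN}

\bibitem[A]{A} V. I. Arnold, Instability of dynamical systems with many
degrees of freedom, Dokl. Akad. Nauk SSSR 156 (1964), 9--12.

\bibitem[AKN]{AKN} V. I. Arnold, V. V. Kozlov, A. I. Neishtadt, Mathematical
aspects of classical and celestial mechanics, 3rd ed., Springer, 2006.

\bibitem[BGH]{BGH} P. Berger, N. Gourmelon, M. Helfter, Every diffeomorphism
is a total renormalization of a close to identity map, arXiv:2210.09064.

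\bibitem[BT]{BT} P. Berger, D. Turaev, On Herman's positive entropy
conjecture, Adv. Math. 349 (2019).

\bibitem[Ch]{Ch} C.-Q. Cheng, Arnold diffusion in nearly integrable
Hamiltonian systems, arXiv:1207.4016.

\bibitem[FS]{FS} B. Fayad, M. Saprykina, Topological weak mixing and
diffusion at all times for a class of Hamiltonian systems, arXiv:2104.05640.

\bibitem[GT1]{GT1} V. Gelfreich, D. Turaev, Universal dynamics in a
neighborhood of a generic elliptic periodic point, Regul. Chaotic Dyn. 15
(2010).

\bibitem[GT2]{GT2} V. Gelfreich, D. Turaev, Arnold diffusion in a priori
chaotic symplectic maps, Comm. Math. Phys. 353 (2017).

\bibitem[GK]{GK} M. Guardia, V. Kaloshin, Orbits of nearly integrable systems
accumulating to KAM tori, arXiv:1412.7088.

\bibitem[Gu]{Gu} A. Gulkanov, The Arnold diffusion conjecture for generic
analytic Hamiltonian systems with three or more degrees of freedom,
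arXiv:2612.36634.

\bibitem[H]{H} M. Herman, Some open problems in dynamical systems, Doc. Math.,
Extra Vol. ICM II (1998), 797--808.

\bibitem[KS]{KS} V. Kaloshin, M. Saprykina, An example of a nearly integrable
Hamiltonian system with a trajectory dense in a set of maximal Hausdorff
dimension, Comm. Math. Phys. 315 (2012).

\bibitem[KZ]{KZ} V. Kaloshin, K. Zhang, Arnold diffusion for smooth systems
of two and a half degrees of freedom, Princeton University Press, 2020.

\bibitem[Ka]{Ka} A. Katok, Bernoulli diffeomorphisms on surfaces, Ann. of
Math. 110 (1979).

\bibitem[LMS]{LMS} L. Lazzarini, J.-P. Marco, D. Sauzin, Measure and capacity
of wandering domains in Gevrey near-integrable exact symplectic systems,
arXiv:1507.02050.

\bibitem[MS]{MS} J.-P. Marco, D. Sauzin, Wandering domains and random walks
in Gevrey near-integrable systems, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[Mo]{Mo} R. Moeckel, Generic drift on Cantor sets of annuli, Contemp.
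Math. 292 (2002).

\bibitem[Mos]{Mos} J. Moser, On the volume elements on a manifold, Trans.
Amer. Math. Soc. 120 (1965).

\bibitem[NP]{NP} M. Nassiri, E. Pujals, Robust transitivity in Hamiltonian
dynamics, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Pr]{Pr} F. Przytycki, Examples of conservative diffeomorphisms of
the two-dimensional torus with coexistence of elliptic and stochastic
behaviour, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[Sm]{Sm} S. Smale, Diffeomorphisms of the 2-sphere, Proc. Amer. Math.
Soc. 10 (1959).

\bibitem[Tu]{Tu} D. Turaev, Polynomial approximations of symplectic dynamics
and richness of chaos in non-hyperbolic area-preserving maps, Nonlinearity 16
(2003).

\end{thebibliography}
\end{document}
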